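\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\title{Euler Characteristics of Arithmetic Teichm\"uller Curves\\ in Every Orbit Closure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\bY}{\overline{Y}}
\newcommand{\tY}{\widetilde{Y}}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\br}{br}
\DeclareMathOperator{\eu}{eu}
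\DeclareMathOperator{\Top}{top}
\DeclareMathOperator{\Th}{Th}

\begin{document}
\maketitle

\begin{abstract}
Let $\M$ be any $\mathrm{GL}_2^+\R$-orbit closure of Abelian differentials, in any genus. We prove that the generating series of the square-tiled surfaces in $\M$ is a quasimodular form for some group $\Gamma_0(N)$. Its weight is at most $2(k+r)$, where $k$ is the rank of $\M$ and $\dim\M=2k+r$. Consequently, the total Euler characteristic of the Teichm\"uller curves in $\M$ generated by surfaces with $d$ squares is determined, for all $d$, by a single quasimodular form. Such results were known for strata, by the character theory of symmetric groups, and for particular loci, by explicit calculation.

The proof uses no classification of orbit closures. We express a completed count as the Euler number of a vector bundle on a manifold lying over a compactification of $\M/\C^*$. We compute this number with a Gaussian Thom form for a truncated Hodge metric. As the truncation is removed, the integrand becomes exponentially close to a theta series at every point.
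\end{abstract}

\section{Introduction}

Let $\M$ be the closure of a $\mathrm{GL}_2^+\R$-orbit in a stratum of Abelian differentials $(X,\omega)$ of genus $g\geq2$, and let $\Sigma$ denote the set of zeros of $\omega$. By Eskin--Mirzakhani--Mohammadi \cite{EMM} and Filip \cite{Filip}, $\M$ is an algebraic variety whose local branches are linear subspaces in the period coordinates $H^1(X,\Sigma;\C)$. Projecting a branch to $H^1(X;\C)$ defines two integers:
\begin{itemize}
\item the \emph{rank} $k$, half the dimension of the image, and
\item the dimension $r$ of the kernel.
\end{itemize}
A form is \emph{square-tiled} if all of its relative periods lie in $\Z[i]$. Let $\nu_\M(n)$ be the number of square-tiled surfaces of area $n$ in $\M$, each weighted by $1/|\mathrm{Aut}(X,\omega)|$.

\paragraph{Quasimodularity.}
A \emph{quasimodular form} for a congruence group $\Gamma$ is a polynomial in the Eisenstein series $E_2$ whose coefficients are holomorphic modular forms for $\Gamma$. It has \emph{weight at most $w$} if it is a sum of homogeneous forms of weights at most $w$. Write $q=e^{2\pi i\tau}$.

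\begin{theorem}\label{thm:main}
For every orbit closure $\M$ there is an $N\geq1$ such that
\[
F_\M(\tau)=\sum_{n\geq1}\nu_\M(n)\,q^n
\]
is a quasimodular form for $\Gamma_0(N)$ of weight at most $2(k+r)$.
\end{theorem}

\begin{remark}
We prove more in Theorem~\ref{thm:linear}: the surfaces may be disconnected, they may carry marked points, and their periods may be subject to congruence conditions. The level is determined by polarization types occurring on $\M$ and its boundary. It is $1$ for connected components of strata. We do not bound it in general.
\end{remark}

\paragraph{Euler characteristics.}
Call a square-tiled surface \emph{primitive} if its relative periods generate $\Z[i]$. Let $\cT_d$ be the disjoint union of the Teichm\"uller curves in $\M/\C^*$ generated by primitive surfaces with $d$ squares, and let $\sigma_j(n)=\sum_{d\mid n}d^j$.

\begin{theorem}\label{thm:euler}
For every orbit closure $\M$, the series
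\[
\sum_{n\geq1}\Bigl(\sum_{d\mid n}\sigma_1(n/d)\,\chi(\cT_d)\Bigr)q^n
\]
is a quasimodular form for some $\Gamma_0(N)$, of weight at most $2(k+r)$. It equals $-F_\M/12$.
\end{theorem}

\begin{remark}
When $\M=\Omega\M_2(2)$, the curve $\cT_d$ is the Weierstrass curve $W_{d^2}$. The formula for $\chi(W_{d^2})$ of Eskin--Masur--Schmoll \cite{EMS} and Bainbridge \cite{Bai} is equivalent to
\[
\nu_\M(n)=\tfrac38\bigl(\sigma_3(n)-(2n-1)\sigma_1(n)\bigr),
\]
which has weight at most $4$. Our Euler characteristics count all automorphisms, so in genus two they are half of those in \cite{Bai}. Theorem~\ref{thm:euler} concerns all of $\cT_d$ and not its individual components.
\end{remark}

\paragraph{Divisor sums.}
In every orbit closure, the count is given by divisor sums up to a small error.

\begin{theorem}\label{thm:error}
There are periodic functions $\beta_{j,w}$ on $\Z^2$ such that, for every $\epsilon>0$,
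\[
\nu_\M(n)=\sum_{\substack{j\geq0,\ w\geq2\\ 2j+w\leq 2(k+r)}}n^j\sum_{ef=n}\beta_{j,w}(e,f)\,e^{w-1}+O\bigl(n^{k+r-1/2+\epsilon}\bigr).
\]
\end{theorem}

For comparison, $\nu_\M(n)$ has average order $n^{2k+r-1}$ unless it vanishes identically.

\paragraph{Outline of proof of Theorem~\ref{thm:main}.}
\begin{enumerate}
\item In \S\ref{sec:compact}, we compactify $\M/\C^*$ to a projective manifold $\bY$. A square-tiled surface is a point of $\bY$ together with a lattice vector lying in the tautological line $L$. Counting all such pairs by an Euler number gives a \emph{completed count} $\widehat\nu(n)$.
\item In \S\ref{sec:limits}, we show that $\widehat\nu(n)-\nu_\M(n)$ is a fixed linear combination of the counts for finitely many linear varieties of smaller dimension. By induction, it suffices to treat $\widehat\nu$.
\item The number $\widehat\nu(n)$ is the integral of a Gaussian Thom form, for any smooth metric on a certain bundle $Q$ of rank $k+r$. The Hodge metric would give a theta series, but it degenerates at the boundary and does not measure relative periods. In \S\ref{sec:metrics}, we replace it by a smooth metric depending on a large parameter $T$.
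\item In \S\ref{sec:theta}, we apply Poisson summation at each point, in the directions where the metric was modified. Up to an exponentially small error, the result is a Siegel theta series for a smaller lattice, which varies with the point. All of these series obey the same transformation law of weight $2(k+r)$. That law survives integration over $\bY$ and the limit $T\to\infty$.
\end{enumerate}

\paragraph{Notes and references.}
Quasimodularity of counts of torus covers goes back to Dijkgraaf \cite{Dij} and Kaneko--Zagier \cite{KZ}. Building on Bloch--Okounkov \cite{BO}, Eskin and Okounkov proved it for strata of Abelian differentials \cite{EO} and of quadratic differentials \cite{EO2}. Eskin--Okounkov--Pandharipande \cite{EOP} treated spin components, and Engel \cite{Engel} treated covers of the other elliptic orbifolds. Leli\`evre and Royer \cite{LR} used quasimodular forms to count the two components of $W_{d^2}$. Goujard and M\"oller \cite{GM} gave a proof for strata through graph sums. These arguments rely on character theory or on an explicit description of the surfaces, and neither is available for a general orbit closure.

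Bainbridge's intersection-theoretic approach was extended to Prym loci by M\"oller \cite{Mol}. Torres-Teigell \cite{TT} determined the asymptotics of the count for the gothic locus. For general $\M$ with $r=0$, Koziarz and Nguyen \cite{KN} proved a rationality statement for the leading asymptotic term. The survey \cite{CM} describes the volume theory of orbit closures. We know of no earlier modularity theorem for general $\M$.

Representing special cycles by theta series with values in differential forms is the idea of Kudla and Millson \cite{KM}. Its relation to the Thom forms of Mathai and Quillen \cite{MQ} is developed by Garcia \cite{Gar}. Poisson summation along isotropic directions is a standard tool for studying such series near a cusp; see \cite{Bor}. Engel and Smillie \cite{ES} used theta series to count convex tilings of the sphere. Oberdieck and Pixton \cite{OP} proved quasimodularity of the Gromov--Witten cycles of an elliptic curve. Greer and Lian \cite{GL} studied loci of Abelian varieties with an elliptic factor by theta methods.

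The boundary used in \S\ref{sec:limits} is that of Mirzakhani--Wright \cite{MW} and Chen--Wright \cite{CW}, although we prove the facts about it that we need. The passage from $\nu$ to $\widehat\nu$ is analogous to the passage to completed cycles in Hurwitz theory.

\section{Linear varieties}\label{sec:linear}

Limits of connected surfaces can be disconnected, so the induction has to run over a larger class of spaces than orbit closures. This section introduces that class.

\paragraph{Strata.}
A \emph{flat surface} is a triple $(X,\Sigma,\omega)$. Here $X$ is a compact Riemann surface, possibly disconnected, and $\omega$ is a holomorphic one-form which is nonzero on each component. The finite set $\Sigma$ contains the zeros of $\omega$ and meets each component.

Fix $\ell\geq3$. From now on, a \emph{stratum} $\cH$ is the moduli space of flat surfaces with given topology and given orders along $\Sigma$, equipped with a basis of $H^1(X,\Sigma;\Z/\ell)$. A homeomorphism preserving such a basis fixes each component of $X$ and each point of $\Sigma$. If it is holomorphic, it is the identity. Thus $\cH$ is a smooth quasi-projective variety carrying a universal family, and $\C^*$ acts freely on it.

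The cup product induces an alternating form on $H^1(X,\Sigma;\Z)$. The area of a surface with period vector $v$ is
\[
h(v)=\langle\re v,\im v\rangle.
\]
A \emph{lattice point} of $\cH$ is a surface with $v\in H^1(X,\Sigma;\Z[i])$. The number of lattice points of area $n$ is polynomially bounded. Indeed, each is determined by one of finitely many cylinder diagrams and by boundedly many integer lengths, heights and twists, all at most $n$.

A \emph{congruence weight} is a complex function $\phi$ on $H^1(X,\Sigma;\Z[i]/\ell)$, a group which the chosen basis identifies over all of $\cH$. We evaluate it on lattice points by reducing their periods.

\begin{definition}
A \emph{linear variety} is an irreducible closed algebraic subvariety $\M\subset\cH$ whose local branches, in period coordinates, are linear subspaces defined over $\Q$. Let $\br_\M(x)$ be the number of branches through $x$. Let $m(\M)$ be the largest dimension of an isotropic subspace in a branch.
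\end{definition}

Let $\nu_{\M,\phi}(n)$ be the sum of $\br_\M(x)\phi(x)$ over the lattice points $x$ of area $n$.

\begin{theorem}\label{thm:linear}
For any linear variety $\M$ and congruence weight $\phi$, the series $\sum_{n\geq1}\nu_{\M,\phi}(n)q^n$ is a quasimodular form of weight at most $2m(\M)$ for some $\Gamma_1(N)$. If $\phi$ is constant, it is quasimodular for some $\Gamma_0(N)$.
\end{theorem}

\paragraph{Locally linear functions.}
A function on $\cH$ is \emph{locally linear of dimension at most $d$} if, near each point, it is a finite integer combination of indicator functions of rational subspaces of dimension at most $d$.

\begin{lemma}\label{lem:loclin}
Suppose such a function $f$ is supported on an algebraic set of dimension at most $d$. Then there are finitely many linear varieties $\M_i$ of dimension $d$ and integers $\mu_i$ such that $f-\sum\mu_i\br_{\M_i}$ is locally linear of dimension at most $d-1$. If the local expressions for $f$ involve only subspaces of dimension $d$, the difference is zero.
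\end{lemma}

\begin{proof}
Collect equal terms in each local expression. The coefficient of a $d$-dimensional subspace is then the generic value of $f$ on it. The subspaces with nonzero coefficient therefore glue to a closed analytic set of pure dimension $d$. This set lies in the given algebraic set, so it is a union of irreducible components $\M_i$ of that set. The coefficient is locally constant on the normalization of $\M_i$, which is connected.
\end{proof}

\paragraph{Hodge structure.}
Fix a linear variety $\M$, and let $Y$ be the normalization of $\M/\C^*$, a smooth quasi-projective variety. The branches of $\M$ define a local system $V\subset H^1(X,\Sigma;\Q)$ on $Y$. Let $H\subset H^1(X;\Q)$ be its image in absolute cohomology and $R$ the kernel. Set
\[
\Lambda=V_\C\cap H^1(X,\Sigma;\Z[i]),
\]
and let $L\subset V_\C$ be the tautological line bundle.

For orbit closures, the next lemma is due to Filip \cite{Filip}. Once algebraicity is known, it has a short proof.

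\begin{lemma}\label{lem:hodge}
$H$ is a sub-variation of Hodge structure of $H^1(X;\Q)$. In particular, it is symplectic.
\end{lemma}

\begin{proof}
By Deligne's semisimplicity theorem \cite[\S4.2]{Del}, $H$ is the kernel of a flat endomorphism $\varepsilon$. By the theorem of the fixed part \cite[\S4.1]{Del}, the Hodge components of $\varepsilon$ are flat. Let $z\in S^1$ act on $H^{p,q}$ by $z^{p-q}$. Then $zH_\C=\ker(z\varepsilon z^{-1})$ is a flat subbundle, and it contains the image of $L$. The period vectors of $\M$ fill open subsets of $V_\C$, so every flat subbundle containing the image of $L$ contains $H_\C$. Hence $zH_\C=H_\C$.
\end{proof}

Write $\dim H=2k$ and $\dim R=r$. Then $m=m(\M)=k+r$ and $\dim Y=2k+r-1$.

\section{Compactification and the completed count}\label{sec:compact}

In this section, we describe the periods of $\M$ near infinity and use them to define $\widehat\nu(n)$.

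\paragraph{Stable forms.}
Moduli spaces of pointed curves with level $\ell\geq3$ have projective compactifications carrying stable curves \cite[\S2.24]{dJ}. By resolution of singularities, we can therefore choose a projective manifold $\bY\supset Y$ such that:
\begin{itemize}
\item $D=\bY\setminus Y$ is a simple normal crossing divisor, with components $D_j$;
\item each component of the universal curve extends to a stable pointed curve over $\bY$;
\item $L$ extends to a line subbundle of the bundle of stable differentials.
\end{itemize}
The map $Y\to\cH/\C^*$ is proper. So over a point of $D$, either the curve is singular or the form vanishes on one of its components.

Fix Hermitian metrics on the bundles $\mathcal O(D_j)$. Let $\lambda_j$ be $-1/2\pi$ times the logarithm of the norm of the canonical section.

Let $p\in\bY$, and let $U$ be a small polydisk about $p$ in which $D=\{z_1\cdots z_t=0\}$. Each node $e$ of $X_p$ has a vanishing cycle $\delta_e$. Its smoothing parameter is a unit times a nonconstant monomial $\prod z_j^{n_{ej}}$, and the monodromy about $D_j$ is the product of the twists about the $\delta_e$ with exponents $n_{ej}$.

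We use the classical expansion of periods \cite[Ch.~III]{Fay}. Let $\eta$ be a holomorphic family of stable differentials, and let $\gamma$ be a loop or a path joining sections of smooth points. With a suitable sign convention for intersections,
\begin{equation}\label{eq:period}
\int_\gamma\eta-\sum_{j,e}\frac{\log z_j}{2\pi i}\,n_{ej}\,(\delta_e\cdot\gamma)\int_{\delta_e}\eta
\end{equation}
extends holomorphically to $U$. At a point where all $\delta_e$-periods of $\eta$ vanish, its value is the integral of $\eta$ along the limiting path. As $\gamma$ ranges over relative cycles, these functions are the coordinates of $\eta$ in Deligne's canonical extension of $H^1(X,\Sigma;\C)$.

Let $\cV$ be the canonical extension of $V_\C$. We regard $\C^k$ as the subspace $\C^k\times0$ of $\C^m$, and write $a^*$ for the conjugate transpose of $a$.

\begin{lemma}\label{lem:chart}
There is a holomorphic subbundle $E$ of rank $k$ with $L\subset E\subset\cV$ and the following property. Each $p\in\bY$ has a polydisk neighborhood $U$, with rational linear coordinates $(a,b)\in\C^k\times\C^m$ on $V_\C$, such that:
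\begin{enumerate}
\item $R_\C=\{a=0,\ b_1=\dots=b_k=0\}$ and $h=\im(a^*b)$.
\item Over $U\cap Y$, we have $E=\{b=\Pi a\}$, where
\[
\Pi=\Pi_0(z)+\sum_j\frac{\log z_j}{2\pi i}\,\Pi_j
\]
with $\Pi_0$ holomorphic and $\Pi_j$ rational. The map $s=b-\Pi a$ trivializes $Q=\cV/E$ over $U$. A vector is invariant under the monodromy about $D_j$ if and only if $\Pi_ja=0$.
\item The top $k\times k$ block $S_j$ of $\Pi_j$ is symmetric and positive semidefinite, and $\ker S_j=\ker\Pi_j$.
\item The top block of $\Pi$ is symmetric, with imaginary part $A=A_0+\sum\lambda_jS_j$, where $A_0$ is smooth on $U$. For some $\lambda_0>0$, we have $\lambda_j\geq\lambda_0$ on $U$ for $1\leq j\leq t$, and uniformly for $t_j\geq\lambda_0$,
\[
A_0+\sum t_jS_j\asymp1+\sum t_jS_j.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:hodge}, the flat orthogonal projection onto $H$ preserves holomorphic forms. It extends to the canonical extension, so it cuts out a rank $k$ summand $E_H$ of the bundle of stable differentials. This summand contains $L$.

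Choose relative cycles $\gamma_1,\dots,\gamma_r$ which restrict to a basis of $R^*$, keeping their boundaries fixed over all of $Y$. To $\eta\in E_H$, associate the vector of $\cV$ with the same absolute class and the same $\gamma_i$-periods. This vector depends only on the boundaries of the $\gamma_i$, and the construction is the identity on $L$. Let $E$ be the image.

Near $p$, the vanishing cycles span the sum of the images of the logarithms of the monodromies. These logarithms commute with the projection onto $H$. Hence the $\delta_e$ restrict to an isotropic subspace of $H^*$. Choose rational symplectic coordinates $a_1,\dots,a_k,b_1,\dots,b_k$ on $H$ in which each $\delta_e$ is a combination of the $a_i$. Let $b_{k+i}$ be the $\gamma_i$-period. This gives (1).

A form in $E_H$ at $p$ with zero $\delta_e$-periods is holomorphic on the normalization of $X_p$. By Riemann's bilinear relations, its area is $\im(a^*b)$. In particular, a form with $a=0$ vanishes, so $a$ trivializes $E$ near $p$.

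Now \eqref{eq:period} gives (2). It also shows that
\[
a^*S_ja=\sum_en_{ej}|v(\delta_e)|^2,
\]
and that $\Pi_ja$ is a linear function of those $v(\delta_e)$ with $n_{ej}>0$. This gives (3). Finally, positivity of area shows that $A_0(p)$ is positive definite on $\bigcap\ker S_j$. This gives (4) once $U$ is small.
\end{proof}

In these coordinates,
\begin{equation}\label{eq:area}
h(v)=a^*Aa+\im(a^*s).
\end{equation}
The matrix $A$ has an intrinsic meaning. Up to a universal constant, $A^{-1}$ is the Hodge metric on $Q/R_\C=H_\C/H^{1,0}$.

\paragraph{The space of lattice vectors.}
Let $\tY$ be the \'etal\'e space of the direct image of $\Lambda$ on $\bY$. A point of $\tY$ is a point $p\in\bY$ together with a vector $v\in\Lambda$ invariant under the local monodromy at $p$. Flat sections have unique continuation, so $\tY$ is a Hausdorff complex manifold, and $\tY\to\bY$ is a local isomorphism.

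The functions $h$ and $\phi$ are locally constant on $\tY$. Let $\tY_n=\{h=n\}$. We regard $v$ as a holomorphic section of $\cV$ over $\tY$, and $s$ as its image in $Q$.

\begin{lemma}\label{lem:proper}
For any continuous metric on $Q$ over $\bY$, the function $|s|$ is proper on $\tY_n$. If $n<0$, it has no zeros.
\end{lemma}

\begin{proof}
Consider a sequence in $\tY_n$ on which $|s|$ is bounded. By density, we may assume that it lies over $Y$. We may also assume that its image converges to some $p\in\bY$.

In the chart at $p$, equation \eqref{eq:area} and Lemma~\ref{lem:chart}(4) show that $|a|^2+\sum\lambda_j\,a^*S_ja$ is bounded. So $a$ is constant along a subsequence. Since each $\lambda_j$ tends to infinity, $S_ja=0$ for all $j$. The vectors are therefore invariant, and $b=s+\Pi_0a$ is bounded. Along a further subsequence $v$ is constant, and the sequence converges in $\tY_n$.

The last statement follows from \eqref{eq:area}.
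\end{proof}

\paragraph{Completed count.}
A section with compact zero set defines an Euler class $\eu$ with compact support. The bundle $\cV/L$ has rank $\dim Y$, and the zeros of $v\bmod L$ are among those of $s$. We may thus define
\[
\widehat\nu(n)=\int_{\tY_n}\phi\cdot\eu(\cV/L,v).
\]
Split $\cV/L\cong Q\oplus E/L$ smoothly and deform the second component of the section to zero. This gives
\begin{equation}\label{eq:completed}
\widehat\nu(n)=\int_{\tY_n}\phi\cdot\eu(Q,s)\wedge\alpha,
\end{equation}
where $\alpha$ is a smooth closed form on $\bY$ representing $c_{k-1}(E/L)$. In particular, $\widehat\nu(n)=0$ for $n<0$.

\section{Limits of square-tiled surfaces}\label{sec:limits}

The goal of this section is to compare $\widehat\nu$ with the true count.

\begin{theorem}\label{thm:boundary}
There are finitely many linear varieties $\M_i$, congruence weights $\phi_i$ and integers $\mu_i$ such that, for all $n\geq1$,
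\[
\widehat\nu(n)=\nu_{\M,\phi}(n)+\sum_i\mu_i\,\nu_{\M_i,\phi_i}(n).
\]
They satisfy $\dim\M_i<\dim\M$ and $m(\M_i)\leq m(\M)$. If $\phi$ is constant, so are the $\phi_i$.
\end{theorem}

For example, tori with two distinct labeled points are counted by $(n-1)\sigma_1(n)$. Letting the points collide adds $\sigma_1(n)$. The completed count $n\sigma_1(n)$ has pure weight $4$.

\paragraph{Boundary forms.}
Let $L^\times$ be the complement of the zero section of $L$ over $\bY$. A \emph{boundary form} is a point $x=(X,\Sigma,\omega)$ of $L^\times$ which lies over $D$ and has no poles.

The \emph{top} $(X',\Sigma',\omega')$ of $x$ is the normalization of the union of the irreducible components on which $\omega\not\equiv0$. It is marked at the points of $\Sigma$ and at the preimages of the nodes. The connected components of the union of the remaining irreducible components are the \emph{bottom pieces}.

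\begin{lemma}\label{lem:bottom}
Every node of a boundary form lies on a bottom piece, and every bottom piece contains a point of $\Sigma$.
\end{lemma}

\begin{proof}
Let $B$ be a bottom piece, or a node joining two branches of the top. Suppose $B$ has arithmetic genus $g_B$ and is attached at points where $\omega'$ has orders $\kappa_i\geq0$. On a nearby smooth fiber, the subsurface which collapses to $B$ contains
\[
2g_B-2+\sum_i(\kappa_i+2)
\]
zeros, by the Poincar\'e--Hopf theorem. These zeros are marked points, and marked points do not approach nodes. So we are done if this number is positive.

Otherwise, $B$ is an entire component of $X$, or it has genus zero and a single attaching point. In the first case it is marked by assumption, and in the second by stability.
\end{proof}

Collapse a nearby smooth fiber $(X_t,\Sigma_t)$ onto $X$, and then onto $X'/\Sigma'$. This defines a map
\[
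\iota\colon H^1(X',\Sigma';\Z)\to H^1(X_t,\Sigma_t;\Z).
\]
By Lemma~\ref{lem:bottom}, a path in $X'$ with ends in $\Sigma'$ can be continued through the bottom pieces to a relative cycle. So the dual of $\iota$ is onto, and $\iota$ is a split injection. It preserves cup products, and its image is invariant under the local monodromy.

By \eqref{eq:period}, $\omega$ is the value of the flat section $\iota[\omega']$. Conversely, a stable form which is the value of an invariant flat section has no residues. Thus, for $n\geq1$, the zeros of $v\bmod L$ in $\tY_n$ over $D$ are exactly the boundary forms whose top is a lattice point of area $n$.

The \emph{type} of a boundary form consists of two things: the orders of $\omega'$ along $\Sigma'$, and the topological type of the pointed curve obtained by smoothing the nodes interior to the bottom pieces. There are finitely many types. The forms of a given type make up a locally closed algebraic subset of $L^\times$, namely the preimage of the locus obtained by gluing a top to arbitrary stable bottom pieces. Let $\cS$ be a connected component of one of these subsets.

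Over $\cS$, the local system $H^1(X',\Sigma';\Z/\ell)$ embeds by $\iota$ in a constant one, so it is constant. Choosing a basis gives a $\C^*$-equivariant morphism to a stratum,
\[
\Top\colon\cS\to\cH_\cS.
\]
This morphism is proper, because $\bY$ and the moduli spaces of bottom pieces are compact. The pullback $\phi_\cS=\phi\circ\iota$ is a congruence weight on $\cH_\cS$, and $V_\cS=\iota^{-1}(V)$ is a rational local system on $\cS$.

\begin{lemma}\label{lem:rigid}
Let $x\in\cS$, and let $x_1\in L^\times$ be sufficiently close to $x$. Suppose $x_1$ is the value of a flat section $\iota(u)$, with $u\in H^1(X',\Sigma';\C)$. Then $x_1\in\cS$, and its top has period vector $u$.
\end{lemma}

\begin{proof}
Let $B$ be a bottom piece of $x$. About each attaching point, choose a small disk in $X'$ on which $\omega'=d(\zeta^{\kappa+1})$. Let $B_1$ be the part of the curve underlying $x_1$ which corresponds to the union of $B$ and these disks.

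The class $\iota(u)$ vanishes on the vanishing cycles and on all relative cycles in $B_1$. So the form $\omega_1$ of $x_1$ has no poles. On $B_1$ it equals $df$, where $f$ is holomorphic and vanishes at the marked points. By Lemma~\ref{lem:bottom} applied to $x_1$, the function $f$ also vanishes at any nodes of $B_1$. By \eqref{eq:period}, $f$ is close to $\zeta^{\kappa+1}$ near each boundary circle. After moving these circles slightly, we may assume that $f$ maps $B_1$ properly to a disk about $0$.

Every zero of $\omega_1$ is a marked point or a node. Hence $f$ is branched only over $0$ on each normalized component where it is nonconstant. Each such component is therefore a disk, whose center is its only point over $0$. The other components are compact, and $\omega_1$ vanishes on them.

Suppose some center is not a node. Since $B_1$ is connected, it is then a single disk with at most one marked point, which contradicts the stability of $B$. So every center is a node. By Lemma~\ref{lem:bottom}, the disks are attached at their centers to a connected curve on which $\omega_1=0$. Thus $x_1$ has the same type as $x$. The statement about periods follows from the injectivity of $\iota$.
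\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:boundary}]
Over $Y$, the zeros of $v\bmod L$ are the lattice points of the normalization of $\M$. Periods are local coordinates there, so each zero is nondegenerate and has index $1$. These zeros contribute $\nu_{\M,\phi}(n)$.

Now fix $\cS$, and let $x'\in\cH_\cS$ be any point, with period vector $u_0$. The fiber $\Top^{-1}(x')$ is compact. It projects injectively to $\bY$, because $\C^*$ acts freely on $\cH_\cS$. Let $Z_1,\dots,Z_c$ be its connected components.

Along $Z_i$ the family of tops is constant. So $\iota$ is single-valued on a neighborhood of $Z_i$ in $\bY$, and $V_\cS$ is a fixed rational subspace $V_i$ of $H^1(X',\Sigma';\Q)$. By Lemma~\ref{lem:rigid}, $Z_i$ is the whole zero set of $\iota(u_0)\bmod L$ in a small neighborhood. Let $\mathrm{ind}(Z_i)$ be the Euler number of this section there, and define
\[
f_\cS(x')=\sum_i\mathrm{ind}(Z_i).
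\]
The contribution of $\cS$ to $\widehat\nu(n)$ is the sum of $f_\cS\,\phi_\cS$ over the lattice points of area $n$ in $\cH_\cS$.

Let $u$ be close to $u_0$. By properness, the fiber of $\Top$ over $u$ lies close to $\bigcup Z_i$. Its part near $Z_i$ is empty if $u\notin V_{i,\C}$. If $u\in V_{i,\C}$, then by Lemma~\ref{lem:rigid} this part is the zero set of $\iota(u)\bmod L$ near $Z_i$. Its Euler number is $\mathrm{ind}(Z_i)$ by homotopy invariance. Hence, near $x'$,
\[
f_\cS=\sum_i\mathrm{ind}(Z_i)\,\mathbf 1_{V_{i,\C}}.
\]

All of these subspaces have dimension $d=\operatorname{rank}V_\cS$. The algebraic set $\Top(\cS)$ supports $f_\cS$ and is locally contained in their union. By Lemma~\ref{lem:loclin}, $f_\cS$ is an integer combination of functions $\br_{\M_i}$ with $\dim\M_i=d$.

We have $m(\M_i)\leq m(\M)$, because $\iota$ embeds $V_i$ in $V$ and preserves the alternating forms. If $d=\dim\M$, then $V$ would lie in the image of $\iota$. Lemma~\ref{lem:rigid} would then place points of $L^\times$ over $Y$ in $\cS$, which is absurd. Summing over the finitely many $\cS$ completes the proof.
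\end{proof}

\section{Metrics on $Q$}\label{sec:metrics}

In this section, we construct the metrics with which we will evaluate \eqref{eq:completed}. Fix a finite cover of $\bY$ by charts as in Lemma~\ref{lem:chart}, shrunk so that all transition functions are bounded with their derivatives. The parameter $T$ is large, and $c$ and $C$ denote positive constants independent of $T$.

At a point of $Y$ lying in a given chart, set
\[
I=\{j:\lambda_j>T\},\qquad K_I=\bigcap_{j\in I}\ker S_j\subset\C^k.
\]
Let $W_I$ be the Euclidean orthogonal complement of $K_I$ in $\C^m$, and let $P_I$ be the orthogonal projection onto $W_I$. As a subspace of $Q$, the space $W_I$ is spanned by $R$ and the images of the logarithms of monodromy about the $D_j$ with $j\in I$. It is therefore independent of the chart when $T$ is large.

We measure differential forms in a chart with the Riemannian metric
\[
g_T=\sum_{j\leq t}\frac{|dz_j|^2}{|z_j|^2+e^{-4\pi T}}+\sum_{j>t}|dz_j|^2.
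\]
Its volume is $O(T^t)$. The form $dz_j/z_j$ is bounded for $g_T$ where $\lambda_j\leq T+2$.

\begin{prop}\label{prop:metric}
There is a smooth Hermitian metric on $Q$ over $\bY$, written in each chart as $|s|^2=s^*G^{-1}s$, with the following properties over $Y$.
\begin{enumerate}
\item For $a\in\C^k$ we have $a^*Ga\leq a^*Aa$, with equality when $a\in K_I$.
\item We have $c(1+TP_I)\leq G\leq CT$.
\item The Chern connection matrix and its curvature are $O(T^C)$ for $g_T$.
\end{enumerate}
\end{prop}

\begin{proof}
Fix a smooth convex function $\rho$ with $\rho(x)=0$ for $x\leq0$ and $\rho(x)=x-1$ for $x\geq2$. Put $\lambda_j^T=\lambda_j-\rho(\lambda_j-T)$. This function is smooth on $\bY$. It equals $\lambda_j$ where $\lambda_j\leq T$, and
\[
\min(\lambda_j,T)\leq\lambda_j^T\leq\min(\lambda_j,T+1).
\]
In each chart $U$, define the block matrix
\[
G_U=\begin{pmatrix}A_0+\sum_j\lambda_j^TS_j&0\\0&T\end{pmatrix},
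\]
with diagonal blocks of sizes $k$ and $r$. By Lemma~\ref{lem:chart}, it satisfies (1) and (2). Both $dG_U$ and $\partial\bar\partial G_U$ are $O(T)$ for $g_T$.

Regard $G_U$ as a Hermitian form on $Q^*$. Property (1) says that on the annihilator of $R$, this form is at most the dual Hodge metric, with equality on the annihilator of $W_I$. So (1) is independent of the chart. So is (2), up to constants. Both conditions are convex.

We may therefore glue the $G_U$ by a fixed partition of unity. The result satisfies (1) and (2) and the same derivative bounds. Since $G^{-1}$ is bounded, (3) follows.
\end{proof}

\paragraph{Thom forms.}
We recall the Mathai--Quillen construction \cite{MQ}, \cite[\S1.6]{BGV}. For a section $s$ of a Hermitian bundle of rank $m$ with unitary connection, there are universal $2m$-forms $\omega_0,\dots,\omega_m$. The form $\omega_j$ is a homogeneous polynomial of degree $2j$ in $\nabla s$ and degree $m-j$ in the curvature. For each $\kappa>0$, the form
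\[
e^{-\kappa|s|^2}\sum_j(-\kappa)^j\omega_j
\]
is the pullback by $s$ of a closed form on the total space with fiber integral $1$.

Comparing powers of $\kappa$ shows that $\sum_j\psi^{(j)}(|s|^2)\,\omega_j$ is closed for every smooth function $\psi$. If $\psi$ has compact support in $[0,\infty)$, integration by parts shows that the fiber integral is $\psi(0)$. So when also $\psi(0)=1$ and $|s|$ is proper, this form represents $\eu(Q,s)$.

Write $y=\im\tau$. Let $\Th_y(v)$ be the Gaussian form with $\kappa=\pi y$, for the metric of Proposition~\ref{prop:metric} and the section $s$ defined by $v\in\Lambda$. In a chart,
\begin{equation}\label{eq:nabla}
\nabla s=-\sum_j\frac{dz_j}{2\pi iz_j}\,\Pi_ja-(d\Pi_0)\,a+(\text{connection matrix})\cdot s.
\end{equation}
Hence, at each point of $Y$,
\begin{equation}\label{eq:thom}
\Th_y(v)=\Phi(\sqrt y\,a,\sqrt y\,s)\,e^{-\pi y|s|^2}.
\end{equation}
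Here $\Phi$ is an even real polynomial of degree at most $2m$. Its coefficients are differential forms which do not depend on $\tau$.

\section{Theta series}\label{sec:theta}

We now prove the transformation law for the completed count. Throughout, constants may also depend on $\tau$. Define a form on $Y$ by
\[
\Theta_T(\tau)=\sum_{v\in\Lambda}\phi(v)\,q^{h(v)}\,\Th_y(v).
\]

\paragraph{Convergence.}
In a chart, let $J(a)=\{j:S_ja\neq0\}$. Let $g_{T,a}$ be the metric obtained from $g_T$ by replacing its $j$th term with $|dz_j/z_j|^2$ for each $j\in J(a)$.

\begin{lemma}\label{lem:estimate}
Sum over the vectors $v\in\Lambda$ with a given coordinate $a$, and measure forms with $g_{T,a}$. Then
\[
\sum_v|q^{h(v)}|\,e^{-\pi y|s|^2}\sum_j\|\omega_j\|\leq CT^C\exp\Bigl(-c\|a\|^2-c\sum_{j\in J(a)}\lambda_j\Bigr).
\]
\end{lemma}

\begin{proof}
By \eqref{eq:nabla} and Proposition~\ref{prop:metric},
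\[
\|\omega_j\|\leq CT^C(1+\|a\|+|s|)^{2m}.
\]
Use \eqref{eq:area} and complete the square:
\[
2h(v)+|s|^2=a^*(2A-G)a+|s+iGa|^2\geq a^*Aa+|s+iGa|^2.
\]
For fixed $a$, the vector $b$ runs through a coset of a fixed lattice in $\C^m$. Since $G\leq CT$, the sum over $b$ is at most
\[
CT^C(1+\|a\|)^{2m}e^{-\pi y\,a^*Aa}.
\]
Finally, $a$ lies in a lattice and $S_j$ is rational, so $a^*S_ja\geq c$ for $j\in J(a)$. Now apply Lemma~\ref{lem:chart}(4).
\end{proof}

In a direction $j\in J(a)$, the area element of $g_{T,a}$ is comparable to $d\lambda_j\,d\arg z_j$. The bound of Lemma~\ref{lem:estimate} is therefore integrable and summable over $a$.

\begin{prop}\label{prop:series}
For every large $T$,
\[
\widehat F(\tau):=\sum_{n\geq0}\widehat\nu(n)\,q^n=\int_Y\Theta_T(\tau)\wedge\alpha.
\]
\end{prop}

\begin{proof}
Let $\chi$ be a compactly supported cutoff with $\chi(0)=1$. By Lemma~\ref{lem:proper}, we can compute \eqref{eq:completed} using the function $\psi(x)=e^{-\pi yx}\chi(x/\varrho)$, for any $\varrho\geq1$. Let $\varrho\to\infty$. By Lemma~\ref{lem:estimate} and dominated convergence,
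\[
\widehat\nu(n)=\int_{\tY_n}\phi\,\Th_y\wedge\alpha.
\]
The part of $\tY$ over $D$ has measure zero. The same lemma allows us to multiply by $q^n$ and sum over $n\in\Z$ under the integral.
\end{proof}

\paragraph{Poisson summation.}
A function $f$ on the upper half plane \emph{obeys the law of weight $2m$} for $\Gamma$ if, for each $\tau$, there is a polynomial $P_\tau$ of degree at most $2m$ such that
\begin{equation}\label{eq:law}
(c\tau+d)^{-2m}f(\gamma\tau)=P_\tau\Bigl(\frac{c}{c\tau+d}\Bigr)\qquad\text{for all }\gamma=\begin{pmatrix}*&*\\c&d\end{pmatrix}\in\Gamma.
\end{equation}
The function $f$ need not be holomorphic. The properties of this condition that we use are proved in Appendix~\ref{app}.

\begin{prop}\label{prop:poisson}
There is an $N$, independent of $T$, with the following property. For each large $T$ there is a measurable form $\Theta^0_T(\tau)$ on $Y$ such that:
\begin{enumerate}
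\item At each point of $Y$, its coefficients obey the law of weight $2m$ for $\Gamma_1(N)$, and for $\Gamma_0(N)$ if $\phi$ is constant.
\item For each $\tau$,
\[
\int_Y\bigl|(\Theta_T-\Theta_T^0)\wedge\alpha\bigr|=O(T^Ce^{-cT}).
\]
\end{enumerate}
\end{prop}

\begin{proof}
Partition $Y$ into Borel sets, each contained in one chart and having constant $I$. We work on one of these sets. Define rational subspaces of $V_\C$ by
\[
W=\{a=0,\ b\in W_I\},\qquad W^\perp=\{a\in K_I\},
\]
and set
\[
\overline\Lambda=(\Lambda\cap W^\perp)/(\Lambda\cap W),\qquad k'=\dim K_I.
\]
Then $\overline\Lambda=M\otimes\Z[i]$, where $M$ is a lattice of rank $2k'$ with a nondegenerate integral alternating form. Only finitely many lattices $M$ occur, and they do not depend on $T$.

\emph{Terms outside $W^\perp$.}
If $v\notin W^\perp$, then some $j\in J(a)$ has $\lambda_j>T$. By Lemma~\ref{lem:estimate}, all such terms together contribute $O(T^Ce^{-cT})$ to the integral.

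\emph{Terms in $W^\perp$.}
For these terms, $\lambda_j\leq T$ for every $j\in J(a)$, so all coefficients are $O(T^C)$ for $g_T$. Group the terms by their class $\bar v\in\overline\Lambda$. The quantities $a$ and $h(v)$ depend only on $\bar v$.

Write $s=s_1+s_2$, where $s_1\in W_I$ and $s_2$ is orthogonal to $W_I$ in our metric on $Q$. Then $s_2$ is a linear function of $\bar v$. For fixed $\bar v$, the vector $s_1$ runs through finitely many cosets of $\ell(\Lambda\cap W)$, on each of which $\phi$ is constant.

By Proposition~\ref{prop:metric}(2), $|s_1|^2\asymp\|s_1\|^2/T$. So the Fourier transform of \eqref{eq:thom} in $s_1$ is a polynomial times a Gaussian bounded by $e^{-cT\|\xi\|^2}$. By Poisson summation, we may replace the sum over $s_1$ by an integral, with an error at most
\begin{equation}\label{eq:error}
CT^Ce^{-cT}(1+\|a\|+|s_2|)^{2m}\,|q^{h(\bar v)}|\,e^{-\pi y|s_2|^2}.
\end{equation}
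The integral is over a complex vector space of dimension $m-k'$. After the substitution $s_1\mapsto s_1/\sqrt y$, it gives the main term
\begin{equation}\label{eq:mainterm}
y^{k'-m}\,\bar\phi(\bar v)\,\overline\Phi(\sqrt y\,\bar v)\,q^{h(\bar v)}\,e^{-\pi y|s_2|^2}.
\end{equation}
Here $\bar\phi$ is the average of $\phi$ over the class $\bar v$, and it is periodic modulo $\ell$. The form-valued polynomial $\overline\Phi$ is even, has degree at most $2m$, and is independent of $\tau$. We define $\Theta^0_T$ to be the sum of \eqref{eq:mainterm} over $\overline\Lambda$.

\emph{The remaining Gaussian.}
Let $\bar b$ and $\bar s$ be the Euclidean projections of $b$ and $s$ to $K_I$. Let $\overline\Pi$ and $\overline A$ be the compressions of the top block of $\Pi$ and of $A$ to $K_I$. Then $(a,\bar b)$ are coordinates on $W^\perp/W$. We have $\bar s=\bar b-\overline\Pi a$, and $\overline\Pi$ is symmetric with imaginary part $\overline A>0$.

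The quotient metric on $Q/W_I$ is dual to the restriction of $G$ to $K_I$. By the equality in Proposition~\ref{prop:metric}(1), we therefore have exactly
\[
|s_2|^2=\bar s^*\,\overline A^{-1}\bar s.
\]

Decompose $\bar v=v_++v_-$, with $v_+$ in the graph of $\overline\Pi$ and $v_-$ in the graph of its complex conjugate. These graphs are orthogonal for $h$. Let $a_\pm$ be the $a$-coordinate of $v_\pm$, and put $h_\pm=a_\pm^*\overline Aa_\pm$. Then $h=h_+-h_-$ and $\bar s=-2i\overline Aa_-$. Thus $|s_2|^2=4h_-$, and
\[
q^{h(\bar v)}e^{-\pi y|s_2|^2}=e^{2\pi i(\tau h_+-\bar\tau h_-)}.
\]
So $\Theta_T^0$ is a Siegel theta series for $\overline\Lambda$, and (1) follows from Lemma~\ref{lem:theta}.

\emph{The errors.}
We have $c\leq\overline A\leq CT$. The argument of Lemma~\ref{lem:estimate}, applied to $(a,\bar b)$, therefore bounds the sum of \eqref{eq:error} over $\overline\Lambda$ by $CT^Ce^{-cT}$. Since $g_T$ has volume $O(T^C)$, this proves (2).
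\end{proof}

\begin{theorem}\label{thm:completed}
The series $\widehat F$ is a homogeneous quasimodular form of weight $2m$ for $\Gamma_1(N)$, and for $\Gamma_0(N)$ if $\phi$ is constant.
\end{theorem}

\begin{proof}
By Propositions~\ref{prop:series} and~\ref{prop:poisson}, for each $\tau$,
\[
\widehat F(\tau)=\lim_{T\to\infty}\int_Y\Theta_T^0(\tau)\wedge\alpha.
\]
By Lemma~\ref{lem:law}(1), $\widehat F$ obeys the law of weight $2m$. Its coefficients are polynomially bounded by Theorem~\ref{thm:boundary}. Now apply Lemma~\ref{lem:law}(2).
\end{proof}

\section{Euler characteristics}

We can now deduce the theorems stated in \S1 and \S\ref{sec:linear}.

\begin{proof}[Proof of Theorem~\ref{thm:linear}]
Use induction on $\dim\M$. By Theorem~\ref{thm:boundary},
\[
\sum_{n\geq1}\nu_{\M,\phi}(n)q^n=\widehat F-\widehat\nu(0)-\sum_i\mu_i\sum_{n\geq1}\nu_{\M_i,\phi_i}(n)q^n.
\]
The first term is quasimodular of weight $2m(\M)$ by Theorem~\ref{thm:completed}. The remaining series are quasimodular of weight at most $2m(\M)$ by induction. Take a common multiple of the levels.
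\end{proof}

\begin{remark}
If $\M$ is a component of a stratum, so is every $\M_i$, and all the lattices $M$ are unimodular. For constant $\phi$, we then get $N=1$ from Lemma~\ref{lem:theta}. This recovers the level one results for strata and their components without character theory.
\end{remark}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may assume that $\M$ contains a square-tiled surface. By Wright \cite[Theorem~1.1]{Wright}, the field of definition of $\M$ is the intersection of the holonomy fields of its surfaces. So $\M$ is defined over $\Q$.

Take $\ell=3$, and let $\M'\subset\cH$ be the preimage of $\M$. The number of lattice points of area $n$ in $\M'$ is $\nu_\M(n)$ times the degree of the orbifold covering defined by the level structure.

The indicator function of $\M'$ is algebraically constructible. By inclusion--exclusion among branches, it is also locally linear. Apply Lemma~\ref{lem:loclin} repeatedly, noting that each remainder is again constructible. This writes the indicator function as an integer combination of functions $\br_{\M_i}$. Every branch of every $\M_i$ lies in a branch of $\M'$, so $m(\M_i)\leq k+r$. The result follows from Theorem~\ref{thm:linear}.
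\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:euler}]
Let $\nu^{\mathrm{prim}}(d)$ be the weighted number of primitive surfaces with $d$ squares in $\M$. The group $\mathrm{SL}_2\Z$ acts on the groupoid of these surfaces, and $\cT_d$ is the quotient of the product of this groupoid with the upper half plane. Since $\chi(\mathrm{SL}_2\Z)=-1/12$,
\[
\chi(\cT_d)=-\nu^{\mathrm{prim}}(d)/12.
\]

The relative periods of any square-tiled surface generate a sublattice of $\Z[i]$ of some index $e$. There are $\sigma_1(e)$ such sublattices. For each one, choose an element of $\mathrm{GL}_2^+\R$ carrying it onto $\Z[i]$. This element preserves $\M$ and automorphism groups, and it divides areas by $e$. Hence
\[
\nu_\M(n)=\sum_{d\mid n}\sigma_1(n/d)\,\nu^{\mathrm{prim}}(d),
\]
and the claim follows from Theorem~\ref{thm:main}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:error}]
By the structure theorem for quasimodular forms \cite[\S5.3]{Zag}, $F_\M$ is a constant plus a finite sum of series $(q\,d/dq)^jf$. Here $f$ is either $E_2$ or a modular form, of weight $w\geq2$, and $w+2j\leq2(k+r)$.

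Split each modular form into an Eisenstein series and a cusp form. The Eisenstein series and $E_2$ give the divisor sums. By Deligne's bound \cite[Th\'eor\`eme~8.2]{Weil}, each cusp form contributes $O(n^{j+(w-1)/2+\epsilon})$, and $j+(w-1)/2\leq k+r-1/2$.
\end{proof}

\appendix
\section{The transformation law}\label{app}

This appendix proves the two standard facts about \eqref{eq:law} that were used above. The group $\Gamma$ is a congruence subgroup.

\begin{lemma}\label{lem:law}
\begin{enumerate}
\item The law of weight $2m$ is preserved by linear combinations, by absolutely convergent integrals over a parameter, and by pointwise limits.
\item A power series in $q$ with polynomially bounded coefficients which obeys this law is a quasimodular form of weight $2m$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose $\gamma_0,\dots,\gamma_{2m}\in\Gamma$ with distinct ratios $[c:d]$. The corresponding numbers $c/(c\tau+d)$ are distinct for every $\tau$. So $P_\tau$ is determined by Lagrange interpolation from the values $f(\gamma_i\tau)$. For each $\gamma$ and $\tau$, the law is then a fixed linear relation among $2m+2$ values of $f$. This proves (1).

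In case (2), the interpolation formula shows that the coefficients of $P_\tau$ are holomorphic and of moderate growth. Together with \eqref{eq:law}, this is the intrinsic definition of a quasimodular form. It is equivalent to being a polynomial in $E_2$ with modular coefficients \cite{KZ}, \cite[\S5.3]{Zag}.
\end{proof}

\begin{lemma}\label{lem:theta}
Let $M$ be a lattice of rank $2k'$ with a nondegenerate integral alternating form. On $M\otimes\C$, let $h(v)=\langle\re v,\im v\rangle$, and write $h=h_+-h_-$ using an orthogonal splitting into a positive and a negative subspace. Let $\phi$ be a function on $M\otimes\Z[i]$ which is periodic modulo $\ell$, and let $\Phi$ be an even polynomial of degree at most $2m$ in the real coordinates. Then
\[
\vartheta(\tau)=y^{k'-m}\sum_{v\in M\otimes\Z[i]}\phi(v)\,\Phi(\sqrt y\,v)\,e^{2\pi i(\tau h_+(v)-\bar\tau h_-(v))}
\]
obeys the law of weight $2m$ for $\Gamma_1(N)$, where $N$ depends only on $M$ and $\ell$. If $\phi$ is constant, it obeys the law for $\Gamma_0(N)$, where $N$ is the exponent of $M^\vee/M$.
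\end{lemma}

\begin{proof}
The quadratic form $h$ is integral and has real signature $(2k',2k')$. Let $\Delta$ be the Laplacian of its majorant. By linearity, we may assume $\Phi=e^{-\Delta/8\pi}p$, where $p$ is homogeneous of degrees $m_+$ and $m_-$ in the positive and negative variables. Here $m_++m_-$ is even and at most $2m$. Then
\[
\Phi(\sqrt y\,v)=y^{(m_++m_-)/2}\,(e^{-\Delta/8\pi y}p)(v).
\]

By the transformation formula for Siegel theta series \cite[Theorem~4.1]{Bor}, the series
\[
\theta=\sum_v\phi(v)\,(e^{-\Delta/8\pi y}p)(v)\,e^{2\pi i(\tau h_+-\bar\tau h_-)}
\]
has weight $(k'+m_+,\,k'+m_-)$ for some $\Gamma(N)$. It is also invariant under $\tau\mapsto\tau+1$, so it has this weight for $\Gamma_1(N)$. The lattice is an orthogonal sum of hyperbolic planes, scaled by the elementary divisors of $M$. So for constant $\phi$, the series transforms under the stated $\Gamma_0(N)$ with trivial character.

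It follows that $f=y^{k'+m_-}\theta$ transforms like a modular form of weight $w=m_+-m_-$. We have $\vartheta=y^{-j}f$, where $j=m-w/2$ is an integer between $0$ and $2m$. Finally,
\[
\frac1{\im\gamma\tau}=(c\tau+d)^2\Bigl(\frac1y-\frac{2ic}{c\tau+d}\Bigr),
\]
so \eqref{eq:law} holds with $P_\tau(x)=(1/y-2ix)^jf(\tau)$.
\end{proof}

\end{document}
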